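\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\ra}{\rightarrow}
\newcommand{\thra}{\twoheadrightarrow}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title{Simple and symmetric \'etale covers of hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
Let $k$ be an algebraically closed field of odd characteristic. We show that each non-abelian finite simple group is the Galois group of an \'etale cover of all but finitely many hyperelliptic curves over $k$, and that each hyperelliptic curve of genus at least $2000$ has \'etale covers with group $S_n$ for all $n$. We also decide, over any curve and for any kernel, which \'etale embedding problems have a tame solution branched in a given large set of points. No general position is assumed.
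\end{abstract}

\section{Introduction}

\subsection{Main statements}

Let $k$ be an algebraically closed field of characteristic $p>0$, and $X$ a projective non-singular curve over $k$. When the genus is at least $2$, the finite quotients of $\pi_1(X)$ are not known. Those of order prime to $p$ are the same as in characteristic zero \cite{SGA1}. Extensions by $p$-groups are governed by the theorem of Shafarevich and by its relative forms, due to A.~Pacheco and K.~Stevenson \cite{PS} and to N.~Borne \cite{Bo}. None of these results applies to a non-abelian simple group of order divisible by $p$.

We realize such groups over hyperelliptic curves, always supposed of genus at least $2$.

\begin{thm}\label{main}
Suppose that $p$ is odd.

(i) Let $S$ be a non-abelian finite simple group. Up to isomorphism, and all genera taken together, only finitely many hyperelliptic curves over $k$ have no \'etale Galois cover with group $S$. They are defined over $\overline{\mathbb F}_p$ and have genus less than $12\,|S|^7$.

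(ii) Let $X$ be a hyperelliptic curve over $k$ of genus at least $2000$. Then for every $n\geq 1$ the symmetric group $S_n$ is the Galois group of an \'etale cover of $X$.
\end{thm}

For instance, all symmetric groups occur over the single curve $y^2=x^{p^8}-x$.

The method also extends Borne's theorem to an arbitrary kernel, if tame ramification is allowed. Let $Y\ra X$ be an \'etale Galois cover with group $H$. Its Hasse--Witt coefficients $\delta_{Y,V}$, indexed by the simple $k[H]$-modules $V$, are defined in \cite{Bo} by the decomposition
$$H^0(Y,\Omega_Y)^s\simeq \Omega^2k\oplus\bigoplus_V P(V)^{\oplus\delta_{Y,V}}$$
of the semi-simple differentials. Here $P(V)$ is the projective cover of $V$, and $\Omega^2k$ is the second syzygy of the trivial module.

\begin{thm}\label{relative}
Let $p$ be any prime, $X$ any curve of genus $g$ over $k$, and $Y\ra X$ an \'etale Galois cover with group $H$. Let
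$$1\ra N\ra G\ra H\ra 1$$
be an exact sequence of finite groups. Let $N'$ be the subgroup of $N$ generated by its elements of order prime to $p$, and suppose that $t$ of these elements generate $N'$. Let $\Sigma\subset X(k)$ be any finite set with
$$|\Sigma|>(4g+6t+3)\,|N|^{2g+2t}.$$
Then the embedding problem for $\pi_1^{\rm tame}(X-\Sigma)\thra H$ and $G\thra H$ has a strong solution if and only if, for every simple $k[H]$-module $V$,
\begin{equation}\label{kani}
\dim_kH^1(G/N',V)-\dim_kH^1(H,V)\leq\delta_{Y,V}.
\end{equation}
\end{thm}

Let us compare these statements with earlier work.

By the patching results of M.~Sa\"idi \cite{Sa}, K.~Stevenson \cite{St}, and D.~Harbater and K.~Stevenson \cite{HS}, a group with $g$ generators occurs over the curves in a dense open subset of the moduli space of genus $g$. Tame covers can be built in the same way when the branch points are general. These open sets depend on the group, and the construction does not say which points they contain. In particular it does not give infinitely many groups over one curve defined over $\overline{\mathbb F}_p$. The difficulty is real, since by A.~Tamagawa's theorem \cite{Ta} only finitely many such curves of genus at least $2$ have a given fundamental group.

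Our main tool, Proposition \ref{loss}, bounds the number of positions of a moving branch point at which all covers of a given type disappear. The bound depends on the ramification of the Hurwitz curve in characteristic zero, and on the number of covers at the generic position in characteristic $p$. The reduction of Hurwitz spaces was studied much more precisely by I.~Bouw and S.~Wewers \cite{BW} for groups whose order is divisible by $p$ only once. We need no hypothesis on the group.

Part \ref{ext} deduces Theorem \ref{relative} and Theorem \ref{main} (i). There Proposition \ref{loss} serves to make the bounds explicit, and Zariski density would give unspecified ones. For Theorem \ref{main} (ii), proved in part \ref{sym}, it is essential. We apply it to the five-point covers attached by G.~Frey and E.~Kani to curves of genus $2$ covering an elliptic curve \cite{FK}, \cite{Kani}. The two quantities in the bound are then both compared with $n^3$, so that their ratio is bounded independently of $n$ and $p$. To pass from branched covers of the line to \'etale covers of a hyperelliptic curve we use Abhyankar's lemma, as in \cite{BT} and \cite{Po}.

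We fall short of describing all the finite quotients of any $\pi_1(X)$. We have no analogue of Theorem \ref{main} for an arbitrary curve, or for hyperelliptic curves in characteristic $2$.

\section{Loss of covers in a family}

\subsection{Notations}

\subsubsection{Curves and groups}

Unless otherwise stated, curves are connected, projective and non-singular. A \emph{$G$-cover} is a connected Galois cover whose group is identified with $G$. It is \emph{branched in} $\Delta$ if it is \'etale outside $\Delta$, and \emph{pointed} if a point is chosen above a base point outside $\Delta$.

Given epimorphisms $\alpha:\pi\thra H$ and $G\thra H$, a weak solution of the embedding problem is a lift $\pi\ra G$ of $\alpha$. It is strong if it is surjective.

\subsubsection{Tame covers}\label{facts}

We use three standard facts. For the first two, see \cite{SGA1}, Expos\'e XIII, \S2 and Appendice I. For the third, see \cite{Sa}, \cite{We}.

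Let $A$ be a complete discrete valuation ring with separably closed residue field, $\cX$ a smooth projective curve over $A$, and $\mathcal D$ a union of disjoint sections.

\begin{enumerate}
\item[(T1)] A tame cover of the closed fibre, branched in $\mathcal D$, lifts uniquely to a tame cover of $\cX$ branched in $\mathcal D$, with the same ramification indices. Tame covers are unchanged by an extension of separably closed base fields.

\item[(T2)] Suppose $A$ has characteristic zero. Then any finite \'etale cover of $\cX-\mathcal D$ is tame on the closed fibre. Its two geometric fibres have the same ramification indices and the same number of connected components.

\item[(T3)] Let $\mathcal P$ be a projective nodal curve over $k[[u]]$, with smooth generic fibre and disjoint marked sections in the smooth locus. Let $Z_0\ra\mathcal P_k$ be a connected admissible cover. This means a finite map of nodal curves, \'etale away from the nodes and marked points and tame there, such that the nodes of $Z_0$ are the preimages of the nodes, with equal indices on their two branches. After adjoining a root of $u$, it is the closed fibre of a finite map $\mathcal Z\ra\mathcal P$ with $\mathcal Z$ normal. The generic fibre is a geometrically connected tame cover, branched in the marked points with the same indices. If $Z_0$ is \'etale over the nodes, this deformation is unique and functorial.
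\end{enumerate}

\subsection{Definition}\label{def}

Let $X$ be a curve over $k$ and $\Delta\subset X(k)$ a finite set. Lift them to a smooth curve $\cX$ over the Witt ring $W(k)$ with disjoint sections, and let $K$ be the fraction field of $W(k)$. We let one further point move on $X$. It is parametrized by a finite map $\cB\ra\cX$ of smooth projective curves over $W(k)$. We write $B$ for the closed fibre of $\cB$, and $g_B$ for its genus.

Fix a finite group $G$. We work either with $G$-covers pointed above a section $x_0$ disjoint from $\Delta$, or, when $G$ has trivial centre, with unpointed $G$-covers. In both cases the covers have no automorphisms.

Let $\cB^\circ\subset\cB$ be the complement of the preimage of $\Delta$, and of $x_0$ in the pointed case. Let
$$\cU\subset\cX\times\cB^\circ$$
be the complement of $\Delta\times\cB^\circ$ and of the graph of $\cB^\circ\ra\cX$. In characteristic zero, the \'etale $G$-covers of the fibres of $\cU\ra\cB^\circ$ have a fine moduli space, finite and \'etale over $\cB^\circ_K$. Indeed they form a locally constant family and have no automorphisms (see \cite{SGA1}, Expos\'e XIII, and \cite{FV} for the description by branch cycles).

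Let $\eta$ be the generic point of $B$, and $\widehat\cO$ the completed strict henselization of $\cO_{\cB,\eta}$. By (T1), a tame $G$-cover of the geometric fibre $\cU_{\bar\eta}$ lifts over $\widehat\cO$. It therefore defines a point of the moduli space with values in the fraction field of $\widehat\cO$. Distinct covers define distinct points, because an isomorphism of generic fibres extends to the lifts by normality.

\begin{defi}
A \emph{Hurwitz curve} $T$ is the smooth compactification of a union of connected components of this moduli space. It need not be connected. We denote by
\begin{itemize}
\item $d$ the degree of $T\ra\cB_K$,
\item $\rho$ the degree of the ramification divisor of $T\ra\cB_K$,
\item $\nu$ the number of tame $G$-covers of $\cU_{\bar\eta}$ whose lift defines a point of $T$.
\end{itemize}
A point $b\in B^\circ(k)$ is \emph{good} for $T$ if there are a finite extension $R$ of $W(k)$, an $R$-point of $\cB^\circ$ lifting $b$, and a $G$-torsor on the corresponding curve $\cU_R$ whose generic fibre is a cover parametrized by $T$.
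\end{defi}

By (T2), if $b$ is good then $\cU_b$ has a connected tame $G$-cover, with the ramification indices of a cover in $T$.

\subsection{Behaviour under specialization : statement}

\begin{prop}\label{loss}
If $\nu>0$, the number of points of $B^\circ(k)$ which are not good for $T$ is at most
$$\frac{2\rho+4d\max(g_B-1,0)}{\nu}.$$
\end{prop}

\begin{rem}
When $B$ is an elliptic curve the degree $d$ does not appear, and $\rho$ can be much smaller than $d$. This is the situation of part \ref{sym}.
\end{rem}

\subsection{Behaviour under specialization : proof}

For a finite extension $R$ of $W(k)$, let $\cT$ be the normalization of $\cB_R$ in the base change of $T$. By Epp's theorem \cite{Epp} we can choose $R$ so that the closed fibre $\cT_k$ is generically reduced. It is then reduced, since $\cT$ is normal. From now on we extend scalars to $R$ without changing the notation.

\subsubsection{Numerical part}

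\begin{lem}\label{num}
Let $C$ be a union of irreducible components of $\cT_k$ which are separable over $B$, and let $\deg C>0$ be its degree over $B$. Then the number of $b\in B(k)$ above which $C$ contains no smooth point of $\cT_k$ is at most
$$\frac{2\rho+4d\max(g_B-1,0)}{\deg C}.$$
\end{lem}

\begin{proof}
Let $C_j$ be the normalizations of all the components of $\cT_k$, of genus $g_j$ and degree $d_j$ over $B$. We have $\sum d_j=d$, because $\cT_k$ is reduced. For a singular point $x$ of $\cT_k$, let $\lambda_x\geq1$ be the colength of its local ring in the normalization. The Euler characteristic of the structure sheaf is constant in the flat family $\cT$. With the Hurwitz formula for $T$, this gives
\begin{equation}\label{chi}
\sum_j(g_j-1)+\sum_x\lambda_x=d(g_B-1)+\rho/2.
\end{equation}

Let $J$ be the set of indices of the components of $C$. For $j\in J$ we have $g_j-1=d_j(g_B-1)+\rho_j/2$, where $\rho_j$ is the degree of the different of $C_j\ra B$. For $j\notin J$ we have $g_j-1\geq0$ if $g_B\geq1$, and $g_j-1\geq-d_j$ if $g_B=0$. In both cases \eqref{chi} yields
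\begin{equation}\label{ineq}
\sum_{j\in J}\rho_j/2+\sum_x\lambda_x\leq\rho/2+d\max(g_B-1,0).
\end{equation}

Now consider the points $c$ of $\coprod_{j\in J}C_j$ which lie over a singular point of $\cT_k$, and let $e_c$ be their ramification indices over $B$. A singular point $x$ has at most $\lambda_x+1\leq2\lambda_x$ branches, so there are at most $2\sum\lambda_x$ such points. Since $\sum(e_c-1)\leq\sum_{j\in J}\rho_j$, we get from \eqref{ineq}
$$\sum_ce_c\leq\sum_{j\in J}\rho_j+2\sum_x\lambda_x\leq 2\rho+4d\max(g_B-1,0).$$
Each point $b$ as in the statement contributes $\deg C$ to the left-hand side.
\end{proof}

\subsubsection{Geometric part}

Each of the $\nu$ covers defines a morphism $\operatorname{Spec}\widehat\cO\ra\cT$ over $\cB$, since $\cT\ra\cB$ is finite. The closed point goes to the generic point $\xi$ of a component of $\cT_k$, and we have local inclusions
$$\cO_{\cB,\eta}\subset\cO_{\cT,\xi}\subset\widehat\cO.$$
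Hence $\cT\ra\cB$ is \'etale at $\xi$, and $\widehat\cO$ is also a completed strict henselization of $\cO_{\cT,\xi}$. The morphism is determined by $\xi$ and by the induced embedding of $k(\xi)$ in the separable closure of $k(B)$.

Let $C$ be the union of the components obtained in this way. They are separable over $B$, and $\deg C\geq\nu$. So Proposition \ref{loss} follows from Lemma \ref{num} and the next lemma.

\begin{lem}
Let $b\in B^\circ(k)$. If $C$ contains a smooth point $z$ of $\cT_k$ above $b$, then $b$ is good.
\end{lem}

\begin{proof}
The scheme $\cT$ is smooth over $R$ at $z$. Choose an open neighbourhood $\mathcal W$ of $z$ above $\cB^\circ$, smooth over $R$ and with irreducible closed fibre. The generic point $\xi$ of this fibre is one of the points considered above.

The scheme $\cU_{\mathcal W}$ is regular, its closed fibre is irreducible, and its generic fibre carries the universal $G$-torsor. After the base change $\cO_{\cT,\xi}\ra\widehat\cO$, this torsor becomes the generic fibre of the lift of a tame cover. It thus becomes unramified at the generic point of the closed fibre. At that point the base change has ramification index $1$ and separable algebraic residue extension, so the torsor was already unramified there.

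By purity of the branch locus, it extends to a $G$-torsor on $\cU_{\mathcal W}$. We restrict this torsor along an $R$-point of $\mathcal W$ through $z$, which exists by Hensel's lemma.
\end{proof}

\section{Extension of covers}\label{ext}

\subsection{Branch points in a given set}

\begin{prop}\label{move}
Let $X$ be a curve of genus $g$, let $\alpha:\pi_1(X)\thra H$ define a cover $Y\ra X$, and let $G\thra H$ have kernel $N$. Let $\Delta\subset X(k)$ be finite, possibly empty, and let $\beta:\pi_1^{\rm tame}(X-\Delta)\ra G$ be a weak solution. Let $n_1,\dots,n_t\in N$ be elements of order prime to $p$ which, together with the image of $\beta$, generate $G$. Put $s=|\Delta|+2t$, and let $\Sigma\subset X(k)$ satisfy
$$|\Sigma|>(3s+4g)\,|N|^{2g+s-1}.$$
Then there are distinct points $x_1,\dots,x_{2t}\in\Sigma-\Delta$ and a tame strong solution branched in $\Delta\cup\{x_1,\dots,x_{2t}\}$, whose ramification index at $x_{2i-1}$ and $x_{2i}$ is the order of $n_i$.
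\end{prop}

\begin{proof}
We may suppose $t\geq1$. Fix a base point $x_0\notin\Delta$.

\emph{Generic branch points.} This step is the usual patching construction (compare \cite{HS}). Blow up $X\times\operatorname{Spec}k[[u]]$ at $t$ points $z_i$ of the closed fibre, outside $\Delta\cup\{x_0\}$. Choose sections $x_{2i-1},x_{2i}$ through two distinct smooth points of the closed fibre on the $i$-th exceptional line. Since $k((u))$ has infinite transcendence degree over $k$, we can take these $2t$ points of $X$ algebraically independent over $k$.

Over $X$ take the possibly disconnected cover defined by $\beta$. Over the $i$-th line take the cover induced from the cyclic cover with group $\langle n_i\rangle$ branched at the two marked points. Glue them $G$-equivariantly over $z_i$, so that the component with stabilizer $\operatorname{im}\beta$ meets the component with stabilizer $\langle n_i\rangle$. The result is connected, and \'etale over the nodes. By (T3) it deforms to a tame $G$-cover with the required indices. By uniqueness of the deformation, its quotient by $N$ is the pullback of $Y$. This gives a strong solution with $x_1,\dots,x_{2t}$ generic, and by (T1) it is defined over the algebraic closure of $k(x_1,\dots,x_{2t})$.

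\emph{Specialization of one point.} Suppose that we have a solution, with the required indices, for which $x_1,\dots,x_{i-1}$ lie in $\Sigma$ and $x_i,\dots,x_{2t}$ are still algebraically independent. We apply \S\ref{def} over the algebraic closure of $k(x_{i+1},\dots,x_{2t})$, with $\cB=\cX$. The point $x_i$ moves and the other $s-1$ points are fixed.

The pointed cover $Y$ lifts to an \'etale cover $\mathcal Y\ra\cX$. Let $T$ parametrize the pointed $G$-covers with the required indices whose quotient by $N$ is $\mathcal Y$. These conditions are locally constant, so $T$ is a Hurwitz curve. The given solution shows that $\nu\geq1$.

In characteristic zero the fundamental group of a fibre of $\cU$ is free of rank $2g+s-1$, so $d\leq|N|^{2g+s-1}$. The map $T\ra\cX_K$ is branched at most at $x_0$ and the $s-1$ fixed points, so $\rho\leq sd$. By Proposition \ref{loss}, at most $(2s+4g)d$ points of $B^\circ$ are not good. As $X-B^\circ$ has $s$ points, $\Sigma$ contains a good point, which we take as the new $x_i$.

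By (T2), the cover at this point is connected and tame, and has the required indices. Its quotient by $N$ is $Y$, because the isomorphism with $\mathcal Y$ on the generic fibre extends by normality. We conclude by induction on $i$.
\end{proof}

\subsection{Application to the embedding problem}

We prove Theorem \ref{relative}. The subgroup $N'$ is characteristic in $N$, hence normal in $G$, and $N/N'$ is a $p$-group. By \cite{Bo}, Theorem 1.1, the inequalities \eqref{kani} hold if and only if $\pi_1(X)\thra H$ lifts to an epimorphism $\pi_1(X)\thra G/N'$.

Suppose that a tame strong solution exists. Its inertia groups lie in $N$ and have order prime to $p$, so they lie in $N'$. Its quotient by $N'$ is therefore \'etale, and \eqref{kani} holds.

Conversely, suppose that \eqref{kani} holds, and choose $\pi_1(X)\thra G/N'$ as above. Let $x\in\Sigma$. The tame fundamental group of an affine curve is projective \cite{ESS}, so this epimorphism lifts to $\beta:\pi_1^{\rm tame}(X-\{x\})\ra G$. The image of $\beta$ and the $t$ given generators of $N'$ generate $G$. Proposition \ref{move} applies with $\Delta=\{x\}$ and $s=2t+1$.
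\qed

\subsection{Application to \'etale covers}

\begin{lem}\label{abh}
Let $X\ra\PP$ be a cyclic cover of degree $m$ prime to $p$, totally ramified over a set $\Sigma$. Let $Z\ra\PP$ be a $G$-cover branched in a proper subset of $\Sigma$, with ramification indices dividing $m$. Then $X$ has an \'etale $G$-cover.
\end{lem}

\begin{proof}
There is a point of $\Sigma$ at which a common subcover of $X$ and $Z$ is both totally ramified and unramified. So the two Galois covers are linearly disjoint, and the normalization of $X\times_{\PP}Z$ is a $G$-cover of $X$. It is \'etale by Abhyankar's lemma.
\end{proof}

\begin{cor}\label{cyclic}
Let $m$ be prime to $p$, and let $G$ be generated by $t\geq 1$ elements of order dividing $m$. Then $G$ is the Galois group of an \'etale cover of every cyclic cover of $\PP$ of degree $m$ with more than $6t\,|G|^{2t-1}$ totally ramified points.
\end{cor}

\begin{proof}
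Apply Proposition \ref{move} to $\PP$, with $H=1$ and $\Delta=\emptyset$, and then Lemma \ref{abh}.
\end{proof}

\begin{rem}
For some curves the condition on $G$ is also necessary. Given $G$, let $m$ be the prime-to-$p$ part of $|G|$, and let $q$ be a large power of $p$. The curve $y^q-y=x^m$ is a cyclic cover of the $y$-line, totally ramified over $\mathbb F_q$. Its $p$-rank is zero by the Deuring--Shafarevich formula. So $G$ is an \'etale Galois group over this curve if and only if $G$ has no quotient of order $p$.
\end{rem}

\subsection{End of the proof of Theorem \ref{main} (i)}

\subsubsection{Large genus}

A non-abelian finite simple group $S$ is generated by three involutions \cite{MSW}, except $\mathrm{PSU}_3(3)$, which is generated by four \cite{Wa}. By Corollary \ref{cyclic} with $m=2$ and $t=4$, it occurs over every hyperelliptic curve with $2g+2>24\,|S|^7$.

\subsubsection{Fixed genus}

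It remains to prove finiteness for each $g\geq2$. We use a degeneration, as in \cite{Sa} and \cite{St}.

\begin{lem}\label{sing}
If $X_0$ is a singular stable curve of genus at least $2$ over $k$, then $S$ is a quotient of $\pi_1(X_0)$.
\end{lem}

\begin{proof}
The group $\pi_1(X_0)$ is the free profinite product of the fundamental groups of the normalized components and of $h$ copies of $\widehat{\mathbb Z}$, where $h$ is the first Betti number of the dual graph.

At least two of these factors are non-trivial. This is clear if $h\geq2$. If $h=1$, some component has positive genus, since the total genus is at least $2$. If $h=0$, the dual graph is a tree with at least two leaves, and these have positive genus by stability.

Each non-trivial factor surjects onto every cyclic group of order prime to $p$. By \cite{GM}, Theorem 3.1 (a), the group $S$ is generated by two elements of order prime to $p$.
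\end{proof}

Let $M=M_{0,2g+2}$ be the moduli space over $\mathbb F_p$ of $2g+2$ ordered distinct points on the line. It is affine, and carries a family of hyperelliptic curves branched at these points. An \'etale $S$-cover of a geometric fibre extends over an \'etale neighbourhood. So the set $F\subset M$ of points with no such cover is closed.

Suppose that $F$ has positive dimension. Then $F$ contains a closed affine curve, and a place at infinity of this curve gives a point of $F$ over $\overline{\mathbb F}_p((u))$ with no limit in $M$. The stable reduction of the corresponding hyperelliptic curve $X$ is singular. Indeed, on a smooth model the hyperelliptic involution would extend, its $2g+2$ fixed points would remain distinct because $p$ is odd, and the quotient would give a limit in $M$.

The geometric fundamental group of $X$ surjects onto the fundamental group of its stable reduction (\cite{SGA1}, Expos\'e X, \S2). By Lemma \ref{sing} it surjects onto $S$, a contradiction.

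Hence $F$ is a finite set of closed points, and all its $k$-points are defined over $\overline{\mathbb F}_p$.
\qed

\begin{rem}
If $p$ does not divide $|S|$ there is no exceptional curve. So the exceptions for a given $S$ are finite in number even when all odd characteristics are taken together.
\end{rem}

\section{Symmetric groups}\label{sym}

In this part $p$ is odd and $n\geq3$. Theorem \ref{main} (ii) will follow from the next statement, in which the constant depends on neither $n$ nor $p$.

\begin{prop}\label{five}
Let $c_1,\dots,c_4$ be distinct points of $\PP(k)$. For all but at most $3456$ other points $c\in\PP(k)$, there is an $S_n$-cover of $\PP$ branched in $\{c_1,\dots,c_4,c\}$ with ramification indices at most $2$.
\end{prop}

Let $E\ra\PP$ be the double cover branched at the $c_i$. We take the point above $c_1$ as origin, so that $\PP=E/\pm1$. We apply \S\ref{def} with $X=\PP$ and $\Delta=\{c_1,\dots,c_4\}$, taking for $\cB$ the double cover branched at the lifts of the $c_i$. Thus $B=E$. Since $S_n$ has trivial centre, we use unpointed covers.

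Let $T$ parametrize the Galois closures of the covers $D\ra\PP$ of degree $n$ and monodromy group $S_n$ such that
\begin{itemize}
\item $D$ has genus $0$,
\item the local monodromy $\sigma_i$ at $c_i$ satisfies $\sigma_i^2=1$,
\item the local monodromy $\tau$ at the moving point is a transposition.
\end{itemize}

\subsection{Ramification in characteristic zero}

\begin{lem}\label{rho}
We have $\rho\leq12n^3$.
\end{lem}

\begin{proof}
We may work over $\mathbb C$, and we keep the letter $E$ for the elliptic curve. The map $T\ra E$ can ramify only over the four points above the $c_i$.

Fix $i$, put the moving point near $c_i$, and describe covers by branch cycles in which $\sigma_i$ and $\tau$ are adjacent. One turn around $c_i$ conjugates $\sigma_i$ and $\tau$ by $\gamma=\sigma_i\tau$ and fixes the other three branch cycles. Since $E\ra\PP$ has index $2$ at $c_i$, the local monodromy of $T\ra E$ conjugates $\sigma_i$ and $\tau$ by $\gamma^2$.

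Write $\tau=(x\,y)$. If $\sigma_i$ fixes both or neither of $x$ and $y$, then $\gamma^4=1$. So $\gamma^2$ is central in the dihedral group $\langle\sigma_i,\tau\rangle$, and the cover is fixed by the local monodromy. Call the cover \emph{special} in the remaining case, where $\sigma_i$ fixes exactly one of $x$ and $y$. It suffices to show that, for each $i$, there are at most $3n^3$ special covers.

For a special cover, $\gamma$ has one $3$-cycle and its other cycles have length at most $2$. The transposition $\tau$ is one of the three supported in this $3$-cycle. The cycles of $\gamma$ are the orbits of $\langle\sigma_i,\tau\rangle$. So replacing the pair $(\sigma_i,\tau)$ by $\gamma$ defines a connected cover $D'\ra\PP$ branched in $\Delta$, still of genus $0$. Each $D'$ comes from at most three special covers.

Let $C$ be the normalization of $D'\times_{\PP}E$. It is connected, since $C\ra D'$ ramifies at the point of index $3$. The cover $C\ra E$ has degree $n$ and exactly one ramification point, of index $3$, lying over the point above $c_i$. So $C$ has genus $2$, and $D'$ is its quotient by the hyperelliptic involution. Hence $C\ra E$ determines $D'\ra\PP$.

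Covers of a torus with a single ramification point, of index $3$ and over a given point, were counted by A.~Eskin, H.~Masur and M.~Schmoll (\cite{EMS}, see also \cite{LR}). In degree $r\geq3$, the number of those which factor through no non-trivial \'etale cover is
$$\frac38\,(r-2)\,r^2\prod_{\ell\mid r}(1-\ell^{-2})\leq\frac38\,r^3,$$
the product being over primes. A torus has $\sum_{f\mid e}f$ connected \'etale covers of degree $e$, all Galois. So the number of covers $C\ra E$ is at most
$$\frac38\,n^3\sum_{e\geq1}e^{-3}\sum_{f\mid e}f=\frac38\,\zeta(2)\zeta(3)\,n^3<n^3.\qedhere$$
\end{proof}

\subsection{Generic covers in characteristic $p$}

Let $\Lambda\simeq\prod_{\ell\neq p}\mathbb Z_\ell^2$ be the maximal prime-to-$p$ quotient of $\pi_1(E)$.

\begin{lem}\label{pairs}
The integer $\nu$ is at least the number of unordered pairs $\{\Lambda_1,\Lambda_2\}$ of open subgroups of $\Lambda$ such that
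$$[\Lambda:\Lambda_1]+[\Lambda:\Lambda_2]=n\quad\text{and}\quad\Lambda_1+\Lambda_2=\Lambda.$$
\end{lem}

\begin{proof}
\emph{Construction.} Let $E_j\ra E$ be the \'etale isogeny defined by $\Lambda_j$, and put $D_j=E_j/\pm1$. The cover $D_j\ra\PP$ is branched in $\Delta$ with indices at most $2$. It is unramified at the image $o_j$ of the origin, which lies above $c_1$. Its normalized pullback to $E$ is $E_j$.

Choose a coordinate with $c_1=0$, and let the moving point be $c=u$. Let $\mathcal P$ be the blow-up of $\PP_{k[[u]]}$ at the point $0$ of the closed fibre. Its closed fibre consists of the original line, marked by $c_2,c_3,c_4$, and an exceptional line $L$, marked by $c_1$ and $c$.

Over the original line take $D_1\sqcup D_2$. Over $L$ attach
\begin{itemize}
\item one double cover branched at $c_1$ and $c$, whose two points over the node are glued to $o_1$ and $o_2$;
\item at each ramified point of $D_1\sqcup D_2$ over the node, a double cover branched at the node and at $c_1$;
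\item at each remaining point over the node, a copy of $L$.
\end{itemize}
Since $p$ is odd, this is an admissible cover of degree $n$, and its source is a tree of rational curves. By (T3) it deforms to a connected cover $D\ra\PP$ of genus $0$ over an algebraic closure of $k((u))$. Its indices over the $c_i$ are at most $2$, and its monodromy at $c$ is a transposition. By (T1) it is defined over the algebraic closure of $k(u)$, so it is a tame cover of $\cU_{\bar\eta}$.

\emph{The covers are distinct.} The model of $D$ given by (T3) has reduced closed fibre, so it remains normal after any finite extension of $k((u))$. Therefore $D_1\sqcup D_2$ is recovered from $D$ by normalizing $\mathcal P$ and restricting to the original line. So $D$ determines the pair $\{\Lambda_1,\Lambda_2\}$.

\emph{The monodromy group is $S_n$.} Consider a factorization $D\ra D'\ra\PP$ with $\deg(D/D')>1$. A transposition acts trivially on any system of blocks of size greater than $1$, so $D'$ is unramified at $c$. It is then a tame cover branched in $\Delta$, and by (T1) it comes from a cover $D'_k$ over $k$.

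Restricting the normalizations of $\mathcal P$ to the original line, we see that both $D_j\ra\PP$ factor through $D'_k$. Pulling back to $E$, both $E_j$ dominate one connected \'etale cover of $E$, of degree $\deg(D'/\PP)$. Since $\Lambda_1+\Lambda_2=\Lambda$, this degree is $1$.

The monodromy group of $D$ is thus primitive. It contains a transposition, so it is $S_n$. By (T1), the lift of its Galois closure is parametrized by $T$.
\end{proof}

\begin{lem}\label{nu}
We have $\nu\geq n^3/288$.
\end{lem}

\begin{proof}
Let $a+b=n$, with $a$ and $b$ positive and prime to $p$. The subgroups $\Lambda_1$ with $\Lambda/\Lambda_1$ cyclic of order $a$ correspond to the points of $\PP(\mathbb Z/a)$, so there are at least $a$ of them. Describe in the same way the subgroups $\Lambda_2$ with cyclic quotient of order $b$.

We have $\Lambda_1+\Lambda_2=\Lambda$ if and only if the two points have distinct images in $\PP(\mathbb F_\ell)$ for every prime $\ell$ dividing both $a$ and $b$. Exactly $\ell^e$ points of $\PP(\mathbb Z/\ell^e)$ avoid a given point of $\PP(\mathbb F_\ell)$. So for each $\Lambda_1$ there are at least $b$ suitable $\Lambda_2$. If $a<b$, we obtain at least $ab$ unordered pairs.

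For $n=3,4,5,6$ take $(a,b)=(1,2),(2,2),(1,4),(2,4)$. Lemma \ref{pairs} gives $\nu\geq1$, and $n^3<288$.

For $n\geq7$ put $m=\lfloor(n-1)/6\rfloor$, so that $m\geq n/12$. Let $0\leq j<m$. As $p\geq3$, one of the integers $a\in\{3j+1,3j+2,3j+3\}$ satisfies $p\nmid a(n-a)$, and we have $a<n/2$. Hence
$$\nu\geq\frac n2\sum_{j=0}^{m-1}(3j+1)\geq\frac n2\,m^2\geq\frac{n^3}{288}.\qedhere$$
\end{proof}

\subsection{Conclusion}

Since $g_B=1$, Proposition \ref{loss} and Lemmas \ref{rho} and \ref{nu} show that at most
$$\frac{2\rho}{\nu}\leq24\cdot288=6912$$
points of $B^\circ$ are not good. Each $c\in\PP(k)-\Delta$ has two preimages in $E$, and the required cover exists as soon as one of them is good. This proves Proposition \ref{five}.

Let finally $X$ be a hyperelliptic curve of genus $g\geq2000$. Theorem \ref{main} (ii) is clear for $n\leq2$. For $n\geq3$, choose $c_1,\dots,c_4$ among the branch points of $X\ra\PP$. There remain $2g-2>3456$ branch points, so by Proposition \ref{five} one of them can be taken as $c$. Lemma \ref{abh} then gives an \'etale $S_n$-cover of $X$.
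\qed

\end{document}
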